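\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\GG}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\newcommand{\KK}{\mathcal K}
\newcommand{\LL}{\mathcal L}
\newcommand{\TT}{\mathcal T}
\newcommand{\dd}{\mathfrak d}
\newcommand{\e}{\varepsilon}
\newcommand{\tm}{t_{\rm mix}}
\DeclareMathOperator{\avg}{avg}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Var}{Var}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}

\begin{document}
\title{Mixing time of critical exponential random graphs}
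\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Glauber dynamics of ferromagnetic exponential random graphs on $n$ vertices, each edge being updated at rate one. Bhamidi, Bresler and Sly showed that it mixes in a time of order $\log n$ at high temperature and exponentially slowly at low temperature. We treat all the remaining, critical, parameters. We decide when the mixing time is polynomial, and in that case we find its asymptotics. For example, at the critical point of the edge--triangle model there is cutoff at time $\frac19(\frac{32}{33})^{2/3}n^{2/3}\log n$. On the two spinodal curves of that model the mixing time is $\Theta(\sqrt n)$, $\Theta(n^{2/3})$ or $\exp(\Theta(\sqrt n))$, according to the sign of an explicit finite-size correction.
\end{abstract}
\maketitle
\noindent{\footnotesize\emph{Keywords} Exponential random graphs, Glauber dynamics, cutoff, critical slowing down, degenerate fixed point, metastability.}

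\section{Introduction}
Exponential random graphs have been used to model networks since the work of Frank and Strauss \cite{FS}. They are Gibbs measures whose energy is a combination of subgraph counts, and they are usually sampled with the Glauber dynamics. For their free energy and phase diagram see \cite{CD,RY}. Bhamidi, Bresler and Sly \cite{BBS} showed that the dynamics is governed by a map $\varphi$ of the unit interval. If $\varphi$ has a single fixed point, and $\varphi'<1$ there, the mixing time is of order $\log n$ updates per edge. If $\varphi$ has two fixed points with $\varphi'<1$, it is at least $e^{cn}$. They called all other parameters \emph{critical}, and their theorems do not cover them. Later work on mixing within a phase \cite{BNN,W} also requires a non-degenerate fixed point.

The equilibrium measure at criticality was understood only recently. Liu, Shao, Shi and Xu \cite{LSSX} disproved a conjecture of \cite{BCM} on the edge--triangle model. They showed that a correction of order $1/n$ to the mean-field equation shifts the edge density and makes its fluctuations Gaussian. Miao and Zhao \cite{MZ} found this correction for general models with a degenerate global maximiser of the free energy. Through the spectral gap, the variance computed in \cite{LSSX} gives a lower bound of order $n^{2/3}$ on the mixing time at the edge--triangle critical point, and simulations show anomalous mixing there \cite{MP}. We know of no earlier result that determines the mixing time at a critical parameter. Critical dynamics has been analysed for the Curie--Weiss model \cite{LLP,DLP}, the mean-field Potts model \cite{CDL} and a vertex-weighted graph model \cite{DEY}. Those chains project to Markov chains of bounded dimension, whereas no such projection is available here.

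In this paper we treat every parameter value of every model of \cite{BBS}. The answer differs from what the mean-field spin systems suggest. With $\binom n2$ spins, they would predict a mixing time of order $n$ at a critical point and $n^{2/3}$ at a spinodal point, in both cases without cutoff. At an ordinary critical point we find order $n^{2/3}\log n$, with cutoff. At an ordinary spinodal point we find either order $\sqrt n$ with cutoff or a stretched exponential, and the order $n^{2/3}$ occurs only on the border between these two cases. The proof also gives cutoff with a bounded window in the whole high temperature phase.

Our approach comes from the work of Bovier and Neukirch \cite{BN} on the survival of a recessive allele, which builds on \cite{BBC}. Their limiting system has a fixed point with a zero eigenvalue, so the approach to it takes a polynomial time, over which the law of large numbers gives no information. They use a ladder of shrinking bounds to tie the fast variables to the slow one, and then insert these bounds into the drift of the slow variable, where second order terms are decisive. We follow this plan, with the edge density as the slow variable and all centred rooted subgraph densities as the fast ones. Two further difficulties arise. The number of fast variables grows with $n$, and control of the slow variable has to be converted into a total variation bound. For the latter we use a localised Bakry--\'Emery estimate \cite{BE}; curvature was related to cutoff in \cite{S,PS}. We combine it with a comparison of generators as in \cite{RR,BrN}.

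\section{Model setup and goals}
\subsection{Introduction of the model}
Let $N=\binom n2$. A graph on $[n]$ is a vector $x\in\{0,1\}^N$ indexed by the pairs $e=uv$, and $m(x)=N^{-1}\sum_ex_e$ is its edge density. Fix graphs $G_1,\dots,G_s$, $s\ge2$, and real numbers $\beta_1,\dots,\beta_s$. The graph $G_i$ has $\mathsf v_i$ vertices, $\mathsf e_i$ edges, $\mathsf s_i$ unordered pairs of adjacent edges and $\mathsf t_i$ triangles. We put $L=\max_i\mathsf v_i$. As in \cite{BBS}, we always assume:
\begin{itemize}
\item[\textbf{(A)}] $G_1$ is a single edge, and $\mathsf e_i\ge2$ and $\beta_i>0$ for $i\ge2$.
\end{itemize}
The model is the probability measure $\mu_n\propto e^H$, where
\[
H(x)=\sum_{i=1}^s\beta_in^{2-\mathsf v_i}\operatorname{inj}(G_i,x)
\]
and $\operatorname{inj}$ counts injective homomorphisms. We identify functions on $\{0,1\}^N$ with multilinear polynomials and write $\partial_e$ for their partial derivatives. Set
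\[
\sigma(u)=\frac{e^u}{1+e^u},\qquad h_e=\partial_eH,\qquad q_e=\sigma(h_e).
\]
A bar, as in $\bar q$, denotes the average over $e$.

In the Glauber dynamics $(X_t)$ each pair $e$ has a Poisson clock of rate one. When it rings, a uniform variable $U$ is drawn and $X_e$ is set to $\mathbf 1\{U\le q_e(X_{t-})\}$. The generator is
\[
\LL f(x)=\sum_e(q_e(x)-x_e)\,\partial_ef(x),
\]
and $P_t$ is the semigroup. The flip rates $|q_e-x_e|$ are bounded below by a positive constant. Chains from all starting points use the same clocks and uniform variables. Since $q_e$ is increasing, they are then ordered between the chains $X^-$ and $X^+$ started from the empty and the complete graph. Let
\[
\dd(t)=\max_x\|P_t(x,\cdot)-\mu_n\|_{\rm TV},\qquad
\bar\dd(t)=\max_{x,x'}\|P_t(x,\cdot)-P_t(x',\cdot)\|_{\rm TV}.
\]
Recall that $\dd\le\bar\dd\le2\dd$ and that $\bar\dd$ is submultiplicative. We write $\tm(\e)=\inf\{t:\dd(t)\le\e\}$ and $\tm=\tm(1/4)$. One unit of time contains on average $N$ steps of the discrete chain of \cite{BBS}.

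\subsection{Goal}
Let
\[
\Psi(y)=2\sum_i\beta_i\mathsf e_iy^{\mathsf e_i-1},\qquad\varphi=\sigma\circ\Psi,\qquad g(y)=\varphi(y)-y .
\]
The function $g$ is analytic and $g(0)>0>g(1)$. It therefore has finitely many zeros in $[0,1]$, which we call \emph{fixed points}. We want to determine $\tm(\e)$ without any assumption on their multiplicities, and to decide whether there is \emph{cutoff}, that is, whether $\tm(\e)/\tm\to1$ for all $\e\in(0,1)$.

\subsection{Assumptions on the model}
\begin{definition}
A fixed point $p$ has \emph{order} $k$ and \emph{coefficient} $\kappa_p\ne0$ if $g(y)\sim\kappa_p(y-p)^k$ as $y\to p$. It is \emph{degenerate} if $k\ge2$.
\end{definition}
Put $\chi(y)=y(1-y)$ and
\begin{gather*}
a(y)=2\sum_i\beta_i\mathsf s_iy^{\mathsf e_i-2},\qquad
b(y)=6\sum_i\beta_i\mathsf t_iy^{\mathsf e_i-3},\\
\Psi_1(y)=\sum_i\beta_i\mathsf e_i(\mathsf v_i-2)(\mathsf v_i+1)y^{\mathsf e_i-1}.
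\end{gather*}
Since $2\mathsf s_i\le\mathsf e_i(\mathsf e_i-1)$, we have
\begin{equation}\label{half}
a\le\Psi'/2 .
\end{equation}
At a degenerate fixed point $\chi\Psi'=\varphi'=1$, so $\chi a\le1/2$. Near such a point we may thus define
\begin{equation}\label{gamma}
\gamma=\chi\left[-\Psi_1+\frac{\chi a\,(\chi a)'}{1-\chi a}+\frac{(\chi^3b^2)'}6\right],\qquad g_n=g+\frac\gamma n .
\end{equation}
This is the correction that was found in equilibrium in \cite{LSSX,MZ}; in the notation of \cite{MZ} it equals $2\chi\mathcal F_1'$. We need it along trajectories and at points that carry no equilibrium mass, and we derive it independently.

The main case is the following.
\begin{itemize}
\item[\textbf{(B)}] The function $g$ changes sign at exactly one point, $p_*$.
\end{itemize}
Then $p_*$ has odd order $k_*$. All other fixed points have even order, and $\kappa_p>0$ if $p<p_*$, while $\kappa_p<0$ if $p\ge p_*$.
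\begin{definition}
Under \textbf{(B)}, a fixed point $p\ne p_*$ is called a \emph{tangency}. It is \emph{open}, \emph{marginal} or \emph{closed} according as $\kappa_p\gamma(p)$ is positive, zero or negative.
\end{definition}
By Theorem \ref{det} below, $\gamma(p)<0$ at every degenerate fixed point, except possibly when $k=2$ and $\kappa_p>0$. Hence tangencies above $p_*$ are open, those below $p_*$ of order at least four are closed, and marginal ones have order two.

\section{Main theorems}\label{sec:main}
Assume \textbf{(B)}. With $k=k_*$, we define
\begin{equation}\label{Tstar}
\begin{aligned}
\lambda_n&=1-\varphi'(p_*),& T_*&=\frac{\log n}{\lambda_n},&&\text{if }k=1,\\
\lambda_n&=k\,|\kappa_{p_*}|^{1/k}\left|\frac{\gamma(p_*)}n\right|^{1-1/k},\quad& T_*&=\frac{k-1}{2k}\,\frac{\log n}{\lambda_n},&&\text{if }k\ge3 .
\end{aligned}
\end{equation}

\begin{theorem}\label{main1}
If $p_*$ is the only fixed point, then for every $\e\in(0,1)$
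\[
\tm(\e)=T_*+O_\e(1/\lambda_n).
\]
In particular, there is cutoff.
\end{theorem}

For an open tangency $p$ of order $k$, let
\[
T(p)=\frac{2\pi}{k\sin(\pi/k)}\,|\kappa_p|^{-1/k}\left|\frac n{\gamma(p)}\right|^{1-1/k}.
\]
Let $T^+$ and $T^-$ be the sums of $T(p)$ over the open tangencies above and below $p_*$, and let $T=\max(T_*,T^+,T^-)$. For a marginal tangency $p$, let $\TT_p$ be the time that the diffusion
\begin{equation}\label{sde}
d\zeta_s=\kappa_p\zeta_s^2\,ds+2\sqrt{\chi(p)}\,d\mathrm B_s
\end{equation}
takes to go from $-\infty$ to $+\infty$. Here $\mathrm B$ is a standard Brownian motion. Let $\TT$ be the sum of independent such variables, one for each marginal tangency.

\begin{theorem}\label{main2}
Assume \textbf{(B)} and that no tangency is closed.
\begin{itemize}
\item[(i)] If no tangency is marginal, or if $T/n^{2/3}\to\infty$, then $\tm(\e)\sim T$ for every $\e\in(0,1)$.
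\item[(ii)] Otherwise, $\dd(sn^{2/3})\to\P(\TT>s)$ at every continuity point $s>0$ of the limit. Thus $\tm\asymp n^{2/3}$ and there is no cutoff.
\end{itemize}
\end{theorem}

In all remaining cases the mixing time is not polynomial.

\begin{theorem}\label{main3}
\begin{itemize}
\item[(i)] Assume \textbf{(B)} and that some tangency is closed. If $k$ is the largest order of a closed tangency, then $\log\tm\asymp n^{1-1/k}$.
\item[(ii)] If \textbf{(B)} fails, then $\tm\ge e^{cn}$ for some $c>0$ and all large $n$.
\end{itemize}
\end{theorem}

Consider the edge--triangle model, $H=h\,\#\{\text{edges}\}+\frac\alpha n\#\{\text{triangles}\}$ with $\alpha>0$. Its critical parameters form the curve
\begin{equation}\label{curve}
\alpha=\frac1{2p^2(1-p)},\qquad h=\log\frac p{1-p}-\frac1{2(1-p)},\qquad 0<p<1 .
\end{equation}
The two spinodal branches meet at the critical point, $p=2/3$.

\begin{corollary}\label{tri}
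Let $p_0=(5+\sqrt{97})/36$. On the curve \eqref{curve} the following holds.
\begin{itemize}
\item[(i)] If $p=2/3$, then $\tm(\e)=\frac19\left(\frac{32}{33}\right)^{2/3}n^{2/3}\log n+O_\e(n^{2/3})$.
\item[(ii)] If $p<p_0$ or $p>2/3$, then $\tm(\e)\sim4\pi p\sqrt{\dfrac{(1-p)\,n}{(3p-2)(18p^2-5p-1)}}$.
\item[(iii)] If $p=p_0$, then $\tm\asymp n^{2/3}$, without cutoff.
\item[(iv)] If $p_0<p<2/3$, then $\log\tm\asymp\sqrt n$.
\end{itemize}
\end{corollary}

\begin{remark}
Theorem \ref{main3} (ii) is a small extension of the low temperature bound of \cite{BBS}, included to complete the list. In part (i) we do not identify the constant in the exponent. The normalisation of $H$ is that of \cite{BBS}, and it matters, since changing the $\beta_i$ by $O(1/n)$ changes $\gamma$.
\end{remark}

\subsection{Outline of the proofs}
\subsubsection{Heuristics leading to the main theorems}
To first order the density solves $\dot m=g(m)$. At a degenerate fixed point the density has no linear restoring force, but by \eqref{half} the degrees still relax at rate at least $1/2$. Degrees and codegrees therefore settle quickly, with relative fluctuations of order $n^{-1/2}$. These enter the drift of $m$ quadratically and turn $g$ into $g_n$. The correction dominates within distance $n^{-1/k}$ of a fixed point of order $k$. At $p_*$ it creates a simple zero with slope about $-\lambda_n$. At a tangency it either opens a narrow passage or creates a shallow well.

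\subsubsection{Organisation of the proofs}
The proofs are divided into three phases:
\begin{itemize}
\item[] \textbf{Phase 1:} Reduction to the edge density (Steps 1 and 2),
\item[] \textbf{Phase 2:} Passage through the tangencies (Steps 3 and 4),
\item[] \textbf{Phase 3:} Relaxation at $p_*$ (Steps 5 to 7).
\end{itemize}

\step{Settings for the steps.} Constants $c,C$ do not depend on $n$, which is large. We set
\[
\theta_n=n^{-1/2}\log n,\qquad \ell=\log^3n .
\]
A quantity is \emph{negligible} if it is $O(e^{-c\log^2n})$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible probability. We fix $\delta>0$ such that the closed $2\delta$-neighbourhoods of the fixed points are disjoint and lie in $(0,1)$, and such that $|g'|\le1/8$ and $\chi a\le3/4$ on those of the degenerate ones. It will be decreased finitely many times.

A \emph{pattern} $F$ is a graph with at least one edge whose vertices are divided into \emph{roots} and \emph{free} vertices. We require that every edge has a free endpoint and that every free vertex lies on an edge. Let $j(F)$ be the number of free vertices. For an injective placement of the roots in $[n]$ and $\xi\in[-1,1]^N$, put
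\[
t_F(\xi)=\avg\prod_{f\in E(F)}\xi_f ,
\]
where the average runs over the injective extensions of the placement. Bounds on $t_F$ are always meant for all placements. The basic examples are
\[
d_u=\avg_w\xi_{uw},\qquad W_{uv}=\avg_w\xi_{uw}\xi_{vw},
\]
and we write $D_{uv}=d_u+d_v$. Let $\GG(y,\eta)$ be the set of graphs $x$ with $|t_F(x-y)|\le\eta$ for all patterns with at most $L+1$ vertices. The empty graph lies in $\GG(0,0)$ and the complete graph in $\GG(1,0)$. By the bounded differences inequality, a sample of $G(n,y)$ lies in $\GG(y,\theta_n)$ w.o.p.

\step{Phase 1: Reduction to the edge density.} Let $p$ be a degenerate fixed point, and let
\[
\tau=\inf\{t\ge0:\max_e|q_e(X_t)-p|>\delta\}.
\]
Let $\cS(\theta)$ be the set of graphs $x$ such that $m=m(x)$ satisfies $|m-p|\le2\delta$ and
\begin{align}
|t_F(x-m)|&\le C_1\theta^{\min(j(F),2)}\quad\text{for all $F$ with at most $L+1$ vertices},\label{S1}\\
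|\bar q(x)-m-g_n(m)|&\le C_1\big(\theta^3+|g(m)|/n\big).\label{S2}
\end{align}

\begin{proposition}\label{reduction}
For a suitable constant $C_1$, every starting point and every $\theta\in[\theta_n,1/\log n]$,
\[
\P\big(X_t\in\cS(\theta)\text{ for all }t\in[\ell,2\ell]\text{ with }t<\tau\big)\ge1-e^{-cn\theta^2}.
\]
\end{proposition}

\step{Phase 2: Passage through the tangencies.} Once the drift is known to this precision, one-dimensional arguments apply.

\begin{proposition}\label{passage}
Let $p$ be an open or marginal tangency, and let $y_0\ne p$ be such that the solution of $\dot y=g(y)$ from $y_0$ tends to $p$. Put $y_1=p+\sgn(\kappa_p)\delta/2$. Let $X_0\in\GG(y_0,O(\theta_n))$, and let $S$ be the first time at which $m(X_t)$ reaches or passes $y_1$. Then, uniformly in $X_0$,
\begin{itemize}
\item[(i)] $X_S\in\GG(y_1,O(\theta_n))$ with probability tending to one,
\item[(ii)] $S/T(p)\to1$ in probability if $p$ is open,
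\item[(iii)] $n^{-2/3}S\to\TT_p$ in law if $p$ is marginal.
\end{itemize}
\end{proposition}

\begin{proposition}\label{trap}
Let $p$ be a closed tangency of order $k$, and let $X_0\in\GG(p-\delta/4,\theta_n)$. With probability tending to one, $m(X_t)\le p+\delta/2$ for all $t\le\exp(cn^{1-1/k})$.
\end{proposition}

\step{Phase 3: Relaxation at $p_*$.} Let $y_+=p-\delta/2$ if $p$ is the first tangency above $p_*$, and $y_+=1$ if there is none. Define $y_-$ symmetrically. We call an order interval $[x^-,x^+]\subset\{0,1\}^N$ an \emph{admissible box} if each of $x^-,x^+$ lies in $\GG(y,n^{-1/3})$ for some $y\in[y_-,y_+]$. If there is no tangency, the whole cube is admissible.

\begin{proposition}\label{upper}
Assume \textbf{(B)} and fix $A>0$. Uniformly over $x,x'$ in a common admissible box,
\[
\|P_t(x,\cdot)-P_t(x',\cdot)\|_{\rm TV}\le Ce^{-A}+o(1)\qquad\text{for }t\ge T_*+A/\lambda_n ,
\]
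where $C$ does not depend on $A$.
\end{proposition}

\begin{proposition}\label{lower}
Assume \textbf{(B)}. Suppose that there is no tangency, or that $k_*\ge3$ and no tangency is closed. Then $\lim_{A\to\infty}\liminf_{n\to\infty}\dd(T_*-A/\lambda_n)=1$.
\end{proposition}

\section{The deterministic system}
\subsection{The large graph approximation}
Away from degenerate fixed points it is enough to enclose the dynamics between two processes with independent edges. The next statement is a quantitative form of the burn-in estimates of \cite{BBS,BNN}.

\begin{proposition}\label{sandwich}
There is a constant $C_0$ with the following property. Let $\eta\in[\theta_n,1]$, $R\ge1$, and let $x^-\le x^+$ with $x^\pm\in\GG(y_0^\pm,\eta)$. Let $y^\pm$ solve
\[
\dot y=[\varphi(y)\pm C_0\eta]_0^1-y,\qquad y^\pm(0)=y^\pm_0,
\]
where $[\cdot]_0^1$ is truncation to $[0,1]$. There are processes $Y^\pm$ such that, with probability at least $1-Re^{-cn\eta^2}$, for all $t\le R$ and all chains started in $[x^-,x^+]$,
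\[
Y_t^-\le X_t\le Y^+_t\qquad\text{and}\qquad Y^\pm_t\in\GG(y^\pm(t),C_0\eta).
\]
At $Y_t^\pm$ the increasing functions $m$, $q_e$ and $\sum_{e'}\partial_{e'}h_e$ are within $O(\eta)$ of $y^\pm(t)$, $\varphi(y^\pm(t))$ and $\Psi'(y^\pm(t))$, respectively.
\end{proposition}

Near a degenerate fixed point the relevant vector field is $g_n$.

\begin{theorem}\label{det}
\begin{itemize}
\item[(i)] If $p$ is a degenerate fixed point and $\varphi''(p)\le0$, then $\gamma(p)<0$.
\item[(ii)] Assume \textbf{(B)} and $k=k_*\ge3$. Then $g_n$ has a zero
\[
p_n=p_*-|\gamma(p_*)/(n\kappa_{p_*})|^{1/k}\big(1+O(n^{-1/k})\big).
\]
For $|z|\le\delta$ we have $g_n(p_n+z)=-z\,\omega_n(z)$ with $\omega_n(z)\asymp\lambda_n+z^{k-1}$. For $z=O(n^{-1/k})$, both $\omega_n(z)$ and $-g'(p_n+z)$ are equal to
\begin{equation}\label{slope}
\lambda_n\big(1+O(n^{-1/k}+n^{1/k}|z|)\big).
\end{equation}
\end{itemize}
\end{theorem}
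At a degenerate global maximiser of the free energy, the sign in (i) is also proved in \cite{MZ}.

\section{Proofs of Theorem \ref{det} and the main theorems}
\subsection{Analysis of the deterministic system}
\begin{proof}[Proof of Theorem \ref{det}]
(i) All functions are evaluated at $p$. Since $\chi\Psi'=1$, we have $\varphi''=(1-2p)\Psi'+\chi\Psi''$. Hence $0\le\chi\Psi''\le(2p-1)\Psi'$, so that $p\ge1/2$ and $\chi'\le0$. The inequalities
\[
2\mathsf s_i\le\mathsf e_i(\mathsf e_i-1),\qquad3\mathsf t_i\le\mathsf s_i,\qquad2(\mathsf e_i-1)\le(\mathsf v_i-2)(\mathsf v_i+1)
\]
give $a'\le\Psi''/2$, $pb\le a$, $pb'\le a'$ and $\Psi_1\ge p\Psi'$. As $\chi a\le1/2$, the second term in the bracket of \eqref{gamma} is at most $\chi a'$. The third is at most $\chi^3aa'/(3p^2)\le\chi a'/6$. Therefore
\[
\gamma\le\chi\Psi'\left(-p+\tfrac7{12}(2p-1)\right)=\frac{2p-7}{12}<0 .
\]
(ii) By (i), $\gamma(p_*)$ and $\kappa_{p_*}$ are both negative, and the intermediate value theorem gives $p_n$. Next,
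\[
-g_n'(y)=k|\kappa_{p_*}|(y-p_*)^{k-1}\big(1+O(|y-p_*|)\big)+O(1/n),
\]
and $\omega_n(z)$ is the average of this function between $p_n$ and $p_n+z$. The average of $(y-p_*)^{k-1}$ over an interval is comparable to its maximum there, which here is of order $\lambda_n+z^{k-1}$. This proves the first estimate, and \eqref{slope} follows from the same formula.
\end{proof}

\step{Expansion of the fields.} Write $x=\rho+\xi$ with $\rho\in[0,1]$. Expanding each product over the edges of $G_i$ gives
\begin{equation}\label{exact}
h_{uv}=\sum_i\beta_i\frac{(n-2)_{\mathsf v_i-2}}{n^{\mathsf v_i-2}}\sum_f\ \sum_{E'\subset E(G_i)\setminus\{f\}}\rho^{\mathsf e_i-1-|E'|}\,t_{E'}(\xi).
\end{equation}
Here $f$ runs over the oriented edges of $G_i$, its endpoints are the roots, placed at $u,v$, and $t_\emptyset=1$. The falling factorial ratio equals $1-(\mathsf v_i-2)(\mathsf v_i+1)/(2n)+O(n^{-2})$. The sets $E'$ with one free vertex are the single edges adjacent to $f$ and the pairs that form a triangle with $f$. Thus
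\begin{equation}\label{local}
h_e=\Psi(\rho)+a(\rho)D_e+b(\rho)W_e+\sum_{j(F)\ge2}c_F(\rho)t_F(\xi)+O(1/n),
\end{equation}
with fixed polynomials $c_F$. This expansion may be differentiated in $\rho$ at fixed $\xi$. Let $t_-,t_\wedge,t_\triangle$ be the statistics of the edge, the two-edge path and the triangle without roots. Averaging \eqref{exact} over $uv$, we get
\begin{equation}\label{global}
\bar h=\Psi-\frac{\Psi_1}n+\Psi't_-+a't_\wedge+\frac{b'}3t_\triangle+\sum_{j(F)\ge4}\tilde c_Ft_F+O\Big(\frac1{n^2}+\frac{\max_F|t_F|}n\Big),
\end{equation}
where all patterns are unrooted and have at most $L$ vertices.

\step{Evolution of the statistics.} Consider a process $X$ that is updated with predictable probabilities $\alpha_e(t)$ in place of $q_e$. The processes $M_e(t)=X_e(t)-X_e(0)-\int_0^t(\alpha_e-X_e)\,ds$ are orthogonal martingales whose brackets grow at rate at most one. Let $\rho$ solve $\dot\rho=\bar\alpha-\rho$, and put $\xi=X-\rho$ and $r_e=\alpha_e-\bar\alpha$. Then $d\xi_e=(r_e-\xi_e)dt+dM_e$. Since $t_F$ is multilinear and no two edges jump together,
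\begin{equation}\label{ito}
dt_F=\Big[-|E(F)|\,t_F+\sum_{f\in E(F)}\avg\Big(r_f\prod_{f'\ne f}\xi_{f'}\Big)\Big]dt+dZ^F,\qquad dZ^F=\sum_e\partial_et_F\,dM_e .
\end{equation}

We use Freedman's inequality in continuous time (see \cite{vdG}). If a martingale $Z$ starts at $0$, has jumps at most $\mathsf j$ and bracket at most $V$, then $\P(\sup|Z|\ge z)\le2\exp(-z^2/(2V+2\mathsf jz))$. Let $\theta\in[\theta_n,1]$ and suppose that
\begin{equation}\label{noise}
\sum_e(\partial_et_F)^2=O(B^2/n),\qquad\max_e|\partial_et_F|=O(B/n).
\end{equation}
Then $Z^F$ varies by at most $B\theta$ on a given unit interval, except with probability $e^{-cn\theta^2}$. As $n\theta^2\ge\log^2n$, a union over polynomially many such events only changes $c$. When \eqref{noise} is known only on a good event, we apply this with the integrand set to zero whenever \eqref{noise} fails. Note that \eqref{noise} always holds with $B=1$. Indeed, $\partial_et_F=O(1/n)$ for the $O(n)$ pairs that meet a root, and $\partial_et_F=O(n^{-2})$ for the others.

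We also need a pathwise fact. Suppose that $dy=(-k_ty+O(B))dt+dZ$ with $1/4\le k_t\le C$, and that $Z$ varies by $O(B)$ on unit intervals. Variation of constants and integration by parts give
\begin{equation}\label{relax}
|y_t|\le e^{-(t-t_0)/4}|y_{t_0}|+O(B).
\end{equation}
If $B\ge n^{-2}$ and $y_{t_0}=O(1)$, then $y_t=O(B)$ for $t\ge t_0+8\log n$.

\begin{proof}[Proof of Proposition \ref{sandwich}]
Start $Y^\pm$ at $x^\pm$ and update it with probability $[\varphi(y^\pm(t))\pm C_0\eta]_0^1$, using the common clocks and uniform variables. Then \eqref{ito} holds with $\rho=y^\pm$ and $r=0$. By \eqref{noise} with $B=1$ and \eqref{relax}, we have $Y^\pm_t\in\GG(y^\pm(t),C\eta)$ for $t\le R$, with the stated probability. Here $C$ does not depend on $C_0$. The last assertion now follows from \eqref{local} and its derivative. In particular, $|q_e(Y_t^\pm)-\varphi(y^\pm(t))|\le C_0\eta$ if $C_0$ is large. Every update therefore preserves the order $Y^-\le X\le Y^+$.
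\end{proof}

\subsection{Proof of the main theorems in Section \ref{sec:main}}
\subsubsection{Phase 1: Reduction to the edge density}
We prove Proposition \ref{reduction}. Take $\alpha_e(t)=q_e(X_{t-})$ and $\rho_0=p$. All statements in Steps 1 and 2 concern times $t\le2\ell$ with $t<\tau$, and hold outside an event of probability $e^{-cn\theta^2}$. At such times $|\rho-p|\le\delta$ and $\max_e|r_e|\le2\delta$. We evaluate $a,b,\chi$ at $\rho_t$, and $\sigma',\sigma''$ at $\Psi(\rho_t)$. By \eqref{half},
\begin{equation}\label{gap}
0\le\sigma'a\le\varphi'(\rho)/2\le3/4 .
\end{equation}

\step{Step 1: Bounds on the fast variables.} The following lemma is one rung of the ladder.
\begin{lemma}\label{rung}
Let $\theta\le\e\le1$, and suppose that $\max_e|r_e|\le\e$ from a deterministic time $t_0$ on. Then, from time $t_0+C\log n$ on,
\begin{itemize}
\item[(a)] $t_F=O(\e)$ if $F$ has at most $2L$ vertices,
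\item[(b)] $t_F=O(\e^2)$ if $F$ has at most $L+1$ vertices and $j(F)\ge2$,
\item[(c)] $\max_e|r_e|\le C_2(\e^2+\theta)$.
\end{itemize}
The constants do not increase when $\delta$ decreases.
\end{lemma}
\begin{proof}
Each application of \eqref{relax} costs a time $8\log n$. Note that $1/n\le\e^2$.

(a) The sum over $f$ in \eqref{ito} is $O(\e)$, and \eqref{noise} holds with $B=1$. So \eqref{relax} applies.

(b) Let $j(F)\ge2$. If $e$ meets a root, prescribing that an edge of $F$ is mapped to $e$ leaves a free vertex. Hence $\partial_et_F=O(\e/n)$ by (a). Thus \eqref{noise} holds with $B=\e$, and the noise is $O(\e\theta)=O(\e^2)$.

Consider the term of an edge $f$ in \eqref{ito}. If some free vertex is not an endpoint of $f$, we fix the image of $f$ and average over the other free vertices. By (a), the term is $O(\e^2)$. This proves the claim when $j(F)\ge3$, even for patterns with up to $2L$ vertices.

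It remains to treat the term of $f=ww'$ when $w,w'$ are the only free vertices. If $f$ is the only edge, this term is $O(1/n)$, because $\sum_er_e=0$. Otherwise let $\Pi$ be the product of $\xi$ over the other edges. By (a) and \eqref{local}, we have $\avg\Pi=O(\e)$, $\bar h=\Psi+O(\e)$ and $r_f=\sigma'(h_f-\bar h)+O(\e^2)$. Thus
\[
\avg(r_f\Pi)=\sigma'\avg\big((h_f-\Psi)\Pi\big)+O(\e^2).
\]
Insert \eqref{local}. Up to an error $O(1/n)$ from coinciding vertices, each term is the statistic of the pattern obtained by replacing $f$ by a pattern from \eqref{local} and deleting isolated free vertices. At least one new free vertex is added, and at least one of $w,w'$ survives. So the result has at least three free vertices and contributes $O(\e^2)$, with one exception. The exception is that one endpoint of $f$ is a leaf of $F$ and the inserted pattern is a single edge at the other endpoint. This reproduces $F$ and contributes $\sigma'a\,t_F$. By \eqref{gap} the restoring rate is still at least $1/4$, and \eqref{relax} gives (b).

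(c) By (b) and \eqref{local},
\begin{equation}\label{r}
h_e-\Psi=aD_e+bW_e+O(\e^2),\qquad r_e=\sigma'(aD_e+bW_e)+O(\e^2).
\end{equation}
Again by (b), the averages over $w$ of $d_w$, $W_{uw}$, $d_w\xi_{vw}$ and $W_{uw}\xi_{vw}$ are $O(\e^2)$. So is $d_ud_v$. Hence the drift of $d_u$ is $-(1-\sigma'a)d_u+O(\e^2)$, and that of $W_{uv}$ is $-2W_{uv}+O(\e^2)$. The noise is $O(\theta)$, so both variables become $O(\e^2+\theta)$. Now use \eqref{r}.
\end{proof}

Choose $\delta\le1/(8C_2)$ and start from $\e=2\delta$. As long as $\e\ge4C_2\theta$, part (c) replaces $\e$ by $\e/2$. After $O(\log n)$ rungs, hence after a time $O(\log^2n)$, we may take $\e=O(\theta)$. Since $m-\rho=t_-=O(\theta^2)$, parts (a) and (b) give \eqref{S1} and $|m-p|\le2\delta$.

\step{Step 2: The drift of the density.} Let $F$ be unrooted with $3\le j(F)\le L+1$. Then $\partial_et_F=O(\theta/n^2)$, so \eqref{noise} holds with $B=\theta^2$ and the noise is $O(\theta^3)$. If $j(F)\ge4$, fixing an edge leaves two free vertices. The sum in \eqref{ito} is then $O(\theta^3)$, and \eqref{relax} gives
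\begin{equation}\label{four}
t_F=O(\theta^3)\qquad\text{for unrooted $F$ with }4\le j(F)\le L+1 .
\end{equation}
We expand the squares below, separate the diagonal terms, and use $\xi_e^2=\chi+(1-2\rho)\xi_e$. Together with \eqref{four} for the four-cycle, this gives
\begin{equation}\label{squares}
\avg d_u^2=t_\wedge+\frac\chi n+O(\theta^3),\qquad\avg W_e^2=\frac{\chi^2}n+O(\theta^3).
\end{equation}
Moreover, $\avg d_ud_v$ and $\avg d_uW_{uv}$ are $O(\theta^3)$, as one sees by averaging first over $v$. The sums in \eqref{ito} for $t_\wedge$ and $t_\triangle$ are $2\avg(r_{uv}d_u)+O(\theta/n)$ and $3\avg(r_eW_e)$. By \eqref{r} and \eqref{squares},
\begin{align*}
dt_\wedge&=\big[-2(1-\sigma'a)t_\wedge+2\sigma'a\chi/n+O(\theta^3)\big]dt+dZ^\wedge,\\
dt_\triangle&=\big[-3t_\triangle+3\sigma'b\chi^2/n+O(\theta^3)\big]dt+dZ^\triangle .
\end{align*}
We have $\sigma'=\chi+O(|g(\rho)|)$, $\sigma''=\chi\chi'+O(|g(\rho)|)$ and $\dot\rho=g(\rho)+O(\theta^2)$. Therefore the differences
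\begin{equation}\label{slaved}
t_\wedge-\frac{\chi^2a}{n(1-\chi a)}\qquad\text{and}\qquad t_\triangle-\frac{\chi^3b}n
\end{equation}
solve equations with restoring rate at least $1/2$ and forcing $O(\theta^3+|g(\rho)|/n)$. As $|g'|\le1/8$, Gronwall's lemma gives $|g(\rho_s)|\le e^{(t-s)/8}(|g(\rho_t)|+C\theta^2)$ for $s\le t$. Variation of constants now shows that, after a further time $O(\log n)$, both differences are $O(\theta^3+|g(\rho_t)|/n)$.

By Taylor's formula,
\[
\bar q=\varphi(\rho)+\sigma'(\bar h-\Psi)+\tfrac12\sigma''\avg(h_e-\Psi)^2+O(\theta^3).
\]
We insert \eqref{global} and \eqref{r}--\eqref{slaved}, and use $\varphi(\rho)+\varphi'(\rho)t_-=\varphi(m)+O(\theta^4)$. Up to $O(\theta^3+|g(m)|/n)$, we obtain
\[
\bar q=\varphi(m)+\frac\chi n\left[-\Psi_1+\frac{\chi^2aa'}{1-\chi a}+\frac{\chi^3bb'}3+\frac{\chi\chi'a^2}{1-\chi a}+\frac{\chi^2\chi'b^2}2\right].
\]
The last term is $\gamma(\rho)/n=\gamma(m)/n+O(\theta^4)$. This is \eqref{S2}. The total waiting time was $O(\log^2n)\le\ell$, so Proposition \ref{reduction} is proved. \qed

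\step{The reduced equation.} Write $m_t=m(X_t)$ and $M=N^{-1}\sum_eM_e$. While $X_t\in\cS(\theta)$, the bound \eqref{S2} says that
\begin{equation}\label{reduced}
dm_t=\big[(1+O(1/n))\,g_n(m_t)+O(\theta^3)\big]dt+dM_t .
\end{equation}
The jumps of $M$ and the rate of its bracket are at most $1/N$. By Freedman's inequality, w.o.p.
\begin{equation}\label{Mbound}
|M_t-M_s|\le Cn^{-1}\sqrt{1+t-s}\,\log n\qquad\text{for all }0\le s\le t\le n^2 .
\end{equation}
On $\cS(\theta)$ we have $|q_e-p|\le\frac98|m-p|+O(\theta)$, and a jump changes $q_e$ by $O(1/n)$. So $\tau$ cannot occur by a jump from a state of $\cS(\theta)$ with $|m-p|\le\delta/2$. Applying Proposition \ref{reduction} at the multiples of $\ell$, we obtain the following.
\begin{itemize}
\item[\textbf{(R)}] W.o.p., if $\tau>\ell$, then $X_t\in\cS(\theta_n)$ for all $t\in[\ell,n^2]$, up to and including the first such time with $|m_t-p|\ge\delta/2$.
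\end{itemize}

\subsubsection{Phase 2: Passage through the tangencies}\leavevmode

\step{Step 3: Open and marginal tangencies.}
\begin{proof}[Proof of Proposition \ref{passage}]
Let $k$ be the order of $p$, and put
\[
z_t=\sgn(\kappa_p)(m_t-p),\qquad B(z)=\sgn(\kappa_p)\,g_n(p+\sgn(\kappa_p)z).
\]
Fix a time $t_0$ at which the solution from $y_0$ is within $\delta/4$ of $p$, and apply Proposition \ref{sandwich} with $\eta=O(\theta_n)$. Since $|g(y)|\le C(y-p)^2$, during $[t_0,t_0+\ell]$ the solutions $y^\pm$ stay on the initial side of $p$, at a distance between $c/\ell$ and $\delta/4+o(1)$. So w.o.p.\ $\max_e|q_e-p|\le\delta$ on this interval, and
\begin{equation}\label{entry}
-\delta/3\le z_{t_0+\ell}\le-c/\ell .
\end{equation}
We reset the time to zero at $t_0+\ell$. By \textbf{(R)}, equation \eqref{reduced} holds with $\theta=\theta_n$ until $|z|\ge\delta/2$. We stop the process on the negligible event that it fails. As $B\ge c$ on $[-\delta/2,-\delta/3]$, the bound \eqref{Mbound} excludes an exit at $-\delta/2$. Part (i) will therefore follow from \textbf{(R)}, (ii) and (iii).

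Let $p$ be open. Then $B(z)\asymp z^k+1/n$ and $|B'|\le CB^{1-1/k}$. The function $U(z)=\int_0^zdz'/B(z')$ thus satisfies $|U'|\le Cn$ and $|U''|\le Cn^{1+1/k}$. The process $z$ makes jumps of size $1/N$ at rate at most $N$. Hence the drift of $U(z_t)$ is
\[
1+O(n\theta_n^3)+O(n^{1+1/k}/N)=1+o(1),
\]
and the bracket of its martingale part grows at a bounded rate. By \eqref{entry} and dominated convergence,
\[
U(\delta/2)-U(z_0)\sim\int_{\mathbb R}\frac{dz}{|\kappa_p|z^k+|\gamma(p)|/n}=T(p).
\]
Doob's inequality on $[0,2T(p)]$ now gives (ii).

Let $p$ be marginal. The drift of $z$ is $\kappa_pz^2(1+O(|z|))+O(|z|/n+\theta_n^3)$, and $\theta_n^3=o(n^{-4/3})$. If $A$ is large, then in the region $|z|\ge An^{-2/3}$ the drift of $-1/z_t$ is at least
\[
\kappa_p/2-C/(N|z|^3)\ge\kappa_p/4 .
\]
Optional stopping has two consequences. First, the expected time to reach $-An^{-2/3}$ is at most $Cn^{2/3}/A$. Second, from $A^2n^{-2/3}$ the process leaves $(An^{-2/3},\delta/2)$ in expected time at most $Cn^{2/3}/A^2$, and it does so at the left end with probability at most $C/A$.

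In between, consider $\zeta_s=n^{2/3}z_{sn^{2/3}}$. Its jumps tend to zero. Locally uniformly, its drift is $\kappa_p\zeta^2+o(1)$ and its bracket grows at rate
\[
n^2N^{-2}\sum_e|q_e-X_e|=4\chi(p)+o(1).
\]
These three properties imply convergence in law to the solution of \eqref{sde}, stopped at $A^2$ \cite[Theorem 7.4.1]{EK}. The diffusion is non-degenerate, so the passage time from $-A$ to $A^2$ converges as well. Letting $A\to\infty$ proves (iii). The same optional stopping bounds show that $\TT_p<\infty$. The support of $\TT_p$ is unbounded, since the diffusion can stay in $[-1,1]$ for any length of time.
\end{proof}

Let $S^+$ be the first time at which $m(X^+_t)\le y_+$, and $S^-$ the first time at which $m(X_t^-)\ge y_-$. Suppose that no tangency is closed. Applying Proposition \ref{passage} to one tangency after the other, we get
\begin{equation}\label{Spm}
S^+=(1+o_\P(1))T^+,\qquad S^-=(1+o_\P(1))T^-+n^{2/3}\TT^{(n)},
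\end{equation}
where $\TT^{(n)}\to\TT$ in law, and $\TT^{(n)}=0$ if no tangency is marginal. In particular, $S^\pm=o_\P(n)$. We then apply Proposition \ref{sandwich} to $X^\pm$ from time $S^\pm$ on. The interval $[y_-,y_+]$ is invariant under the perturbed flows. Hence, with probability tending to one,
\begin{equation}\label{box}
\text{at each time $t\in[S^+\vee S^-,n]$, all chains lie in one admissible box.}
\end{equation}
Take $t=n$ and a stationary chain. It follows that the union of the admissible boxes has $\mu_n$-measure $1-o(1)$. By Proposition \ref{sandwich} again, $m\to p_*$ in $\mu_n$-probability.

\step{Step 4: Closed tangencies.} Here the time horizon is too long for \textbf{(R)}, and we use the full range of $\theta$ in Proposition \ref{reduction}.
\begin{proof}[Proof of Proposition \ref{trap}]
Recall that $\kappa_p>0>\gamma(p)$, and put $\Lambda=n^{1-1/k}$. As in Step 3, w.o.p.\ $m_t\le p$ on $[0,\ell]$, $\tau>\ell$, and \eqref{entry} holds with $t_0=0$.

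For $i\ge1$, let $\Theta_i$ be the least $\theta\in[\theta_n,1/\log n]$ such that $X_t\in\cS(\theta)$ for all $t\in[i\ell,(i+1)\ell]$ with $t<\tau$. Put $\Theta_i=1/\log n$ if there is none. By Proposition \ref{reduction}, for a small $c>0$,
\[
\E\big[e^{cn\Theta_i^2}\,\big|\,\mathcal F_{(i-1)\ell}\big]\le e^{C\log^2n}.
\]
Consider $\lceil2\Lambda/\ell\rceil$ consecutive indices. We treat even and odd $i$ separately and use the exponential Chebyshev inequality. This shows that $\sum_in\Theta_i^2\le\Lambda$, except with probability $e^{-c\Lambda}$. On this event each $\Theta_i$ is at most $n^{-1/(2k)}$, and
\[
\ell\sum_i\Theta_i^3\le\ell\,n^{-3/(2k)}=o(n^{-1/k}).
\]

Fix $\e>0$. For $|u|\le n$, the process $\exp(uM_t-u^2t/N)$ is a supermartingale. Take $u=\pm\e n/20$. For each integer $s$, we get
\[
|M_t-M_s|\le\tfrac\e4\big(n^{-1/k}+(t-s)/n\big)\qquad\text{for all }t\ge s,
\]
except with probability $2e^{-\e^2\Lambda/80}$.

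We take a union bound and note that $n^{-1/k}/\Lambda=1/n$. For a small $c'=c'(\e)>0$, with probability tending to one, \eqref{reduced} yields
\[
\Big|z_t-z_s-\int_s^t(1+O(1/n))B(z_r)\,dr\Big|\le\e\Big(n^{-1/k}+\frac{t-s}n\Big)
\]
for all $\ell\le s\le t<\tau\wedge e^{c'\Lambda}$. Now $B\le-c/n$ on $[-cn^{-1/k},cn^{-1/k}]$ and $B\ge c$ on $[-\delta/2,-\delta/3]$. For small $\e$, the process can neither cross the first interval upwards nor the second downwards. So $|z|<\delta/2$ throughout, and then $\tau$ does not occur before $e^{c'\Lambda}$ either.
\end{proof}

\subsubsection{Phase 3: Relaxation at $p_*$}
From now on $p=p_*$ and $k=k_*$.

\step{Step 5: Gradient bounds.} Let $|\nabla f|^2=\sum_e(\partial_ef)^2$ and $J_{ee'}=\partial_eq_{e'}$. With $\mathsf H_{ee'}=\partial_e\partial_{e'}H\ge0$, we have
\begin{equation}\label{J}
J_{ee'}=\mathsf H_{ee'}\big(\sigma'(h_{e'})+O(1/n)\big).
\end{equation}
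The entries of $J$ are $O(1/n)$ and its row sums are bounded. The discrete product rule gives
\[
\partial_e\LL f=\LL\partial_ef-\partial_ef+\sum_{e'}J_{ee'}\big(\partial_{e'}f+(1-2x_e)\partial_e\partial_{e'}f\big).
\]
Since $\LL(u^2)-2u\LL u=\sum_{e'}|q_{e'}-x_{e'}|(\partial_{e'}u)^2$, it follows that
\begin{align*}
\LL|\nabla f|^2-2\nabla f\cdot\nabla\LL f\ge{}&2|\nabla f|^2-2\nabla f\cdot J\nabla f\\
&+\sum_{e,e'}\Big(c(\partial_e\partial_{e'}f)^2-2J_{ee'}|\partial_ef||\partial_e\partial_{e'}f|\Big).
\end{align*}
The last sum is at least $-c^{-1}\sum_{e,e'}J_{ee'}^2(\partial_ef)^2\ge-C|\nabla f|^2/n$. Thus
\begin{equation}\label{bochner}
\LL|\nabla f|^2-2\nabla f\cdot\nabla\LL f\ge2\KK|\nabla f|^2,\qquad\KK(x)=1-\lambda_{\max}\Big(\frac{J+J^{\mathsf T}}2\Big)-\frac Cn .
\end{equation}
The function $\KK$ need not be positive everywhere, but only its values along the trajectory matter.

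\begin{lemma}\label{gradient}
Fix $x$, $t$ and a deterministic bounded function $\mathsf k$ with $K(s)=\int_0^s\mathsf k\ge-C$ on $[0,t]$. Suppose that w.o.p.\ the chain from $x$ satisfies $\KK(X_s)\ge\mathsf k(s)$ for all $s\le t$. Then, with a negligible $\epsilon_n$ and for all $|f|\le1$,
\begin{align}
|\nabla P_tf|^2(x)&\le C\Big(\int_0^te^{2K(s)}ds\Big)^{-1}+\epsilon_n,\label{grad}\\
\Var(m_t)&\le\int_0^te^{2K(s)}\big(N^{-1}e^{-2K(t)}+\epsilon_n\big)ds .\label{var}
\end{align}
\end{lemma}
\begin{proof}
Let $\Gamma_s=|\nabla P_{t-s}f|^2(X_s)\le4N$. By \eqref{bochner}, $e^{-2K(s)}\Gamma_s$ is a submartingale until the bound on $\KK$ first fails. It is bounded by $CN$, so
\[
e^{-2K(s)}\E\Gamma_s\le e^{-2K(s')}\E\Gamma_{s'}+\epsilon_n\qquad\text{for }s\le s'\le t .
\]
Computing the bracket of the martingale $P_{t-s}f(X_s)$ gives
\[
c\int_0^t\E\Gamma_s\,ds\le\Var f(X_t)\le\int_0^t\E\Gamma_s\,ds .
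\]
The choice $s=0$ and the bound $\Var f(X_t)\le1$ yield \eqref{grad}. The choice $s'=t$ and $f=m$ yields \eqref{var}.
\end{proof}

Suppose that in Proposition \ref{sandwich} both $|y^\pm(t)-p|$ and $\eta$ are at most $\e$. By \eqref{J}, for every graph between $Y_t^-$ and $Y_t^+$,
\begin{equation}\label{crude}
\text{all row and column sums of $J$ are }\varphi'(p)+O(\e),\quad\text{so that}\quad\KK\ge1-\varphi'(p)-C\e .
\end{equation}
For $k\ge3$ this is too weak, since $\lambda_n\ll\theta_n$. The next lemma removes the first order error.

\begin{lemma}\label{curv}
If $k\ge3$ and $x\in\cS(\theta_n)$, then $\KK(x)\ge-g'(m(x))-C\theta_n^2$.
\end{lemma}
\begin{proof}
Take $\rho=m(x)$. We write $\approx$ for equality up to $O(\theta_n^2)$ in each coordinate, and claim that
\[
\mathsf H\mathbf 1\approx\Psi'\mathbf 1+a'D+b'W,\qquad\mathsf HD\approx aD,\qquad\mathsf HW\approx0 .
\]
The first relation is the derivative of \eqref{local} in $\rho$. For the others, note that $(\mathsf H\psi)_{uv}$ is obtained from the sum over embeddings that defines $h_{uv}$ by replacing one factor $x_f$ by $\psi_f$ in all possible ways. Expand the remaining factors as $\rho+\xi$. A term that contains $W_f$, or $d_w$ at a free vertex $w$, is up to $O(1/n)$ a statistic with at least two free vertices and at most $L+1$ vertices. It is $O(\theta_n^2)$ by \eqref{S1}. The terms that contain $d_u$ for the root $u$ add up to $d_u(a+O(\theta_n))$, and likewise for $v$. This proves the claim.

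Let $\hat J=(J+J^{\mathsf T})/2$. We have $\sigma'(h_e)\approx\sigma'+\sigma''(aD_e+bW_e)$. By \eqref{J} there are bounded numbers $\alpha_1,\alpha_2$ with
\[
\hat J\mathbf 1\approx\varphi'\mathbf 1+\alpha_1D+\alpha_2W,\qquad\hat JD\approx\sigma'aD,\qquad\hat JW\approx0 .
\]
By \eqref{half}, $\varphi'-\sigma'a\ge\varphi'/2\ge7/16$. The vector
\[
\psi=\mathbf 1+\frac{\alpha_1}{\varphi'-\sigma'a}D+\frac{\alpha_2}{\varphi'}W
\]
therefore has entries $1+o(1)$, and $\hat J\psi\approx\varphi'\psi$. As $\hat J$ has nonnegative entries, its spectral radius is at most $\max_e(\hat J\psi)_e/\psi_e\le\varphi'+C\theta_n^2$.
\end{proof}

\step{Step 6: The case $k=1$.} We prove Propositions \ref{upper} and \ref{lower} in this case. Write $\lambda=\lambda_n$, and let $1\le t=O(\log n)$. For an admissible box, Proposition \ref{sandwich} applies with $\eta=n^{-1/3}$, and $|y^\pm(s)-p|\le C(e^{-cs}+\eta)$. By \eqref{crude}, Lemma \ref{gradient} holds with $K(s)=\lambda s+O(1)$. Thus, on the box,
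\[
|\nabla P_tf|\le Ce^{-\lambda t},\qquad\Var(m_t)\le Cn^{-2}.
\]
On the segment between two points $x,x'$ of the box, the gradient of a multilinear function is an average of its gradients at points of the box. Hence $|P_tf(x)-P_tf(x')|\le C\sqrt Ne^{-\lambda t}$, which proves Proposition \ref{upper}.

Now let there be no tangency. At time $2T_*$ the chain has mixed, so the variance bound shows that under $\mu_n$ the density is within $O_\P(1/n)$ of some deterministic number. Let $u(t)=\E[m(X_t^+)-m(X_t^-)]$. We pass from $X^-_t$ to $X^+_t$ by adding one edge at a time and use \eqref{crude}. This gives, for $0\le t\le T_*$,
\[
\dot u\ge-\big(\lambda+Ce^{-ct}+C\eta\big)u-\epsilon_n ,
\]
so that $u(T_*-A/\lambda)\ge ce^A/n$. At that time, one of the two means $\E\,m(X_t^\pm)$ is at distance at least $ce^A/(2n)$ from the above number. Chebyshev's inequality proves Proposition \ref{lower}. \qed

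\step{Step 7: The case $k\ge3$.} Put
\[
z_t=m_t-p_n,\qquad\Delta_n=n^{-1}\lambda_n^{-1/2}\asymp n^{-1/2-1/(2k)},\qquad t_2=\lambda_n^{-1}\log^2n .
\]
Start the chain in an admissible box. By Proposition \ref{sandwich} there is a constant $t_0$ such that w.o.p.\ $|m_t-p|<\delta/2$ and $\max_e|q_e-p|\le\delta$ on $[t_0,t_2]$. Let $t_1=t_0+\ell$. By \textbf{(R)}, w.o.p.\ $X_t\in\cS(\theta_n)$ on $[t_1,t_2]$, and there
\begin{equation}\label{zeq}
dz_t=-\tilde\omega_tz_t\,dt+O(\theta_n^3)\,dt+dM_t,\qquad\tilde\omega_t=(1+O(1/n))\,\omega_n(z_t)\ge c\lambda_n .
\end{equation}
For fixed $t$ let $w(s)=\exp(-\int_s^t\tilde\omega)$. This function is increasing and at most $e^{-c\lambda_n(t-s)}$. By \eqref{Mbound}, pathwise,
\[
\int_{t_1}^tw\,dM=w(t_1)(M_t-M_{t_1})+\int_{t_1}^t(M_t-M_s)\,dw(s)=O(\Delta_n\log n).
\]
Since $\theta_n^3=o(\lambda_n\Delta_n)$, we obtain
\begin{equation}\label{zhat}
z_t=\hat z_t+O(\Delta_n\log n),\qquad\hat z_t=z_{t_1}\exp\Big(-\int_{t_1}^t\tilde\omega_s\,ds\Big).
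\end{equation}
As $\Delta_n\log n=o(n^{-1/k})$, Theorem \ref{det} gives $\tilde\omega_t\asymp\lambda_n+\hat z_t^{\,k-1}$. Unless $\hat z\equiv0$, the function $V=\hat z^{\,1-k}$ thus satisfies $\dot V\asymp\lambda_nV+1$. It follows that $|\hat z_{1/\lambda_n}|\le Cn^{-1/k}$, and that $\hat z_{1/\lambda_n}\ge cn^{-1/k}$ if $z_{t_1}\ge c/\ell$. After time $1/\lambda_n$ the function $|\hat z|$ decays at rate at least $c\lambda_n$, so \eqref{slope} gives $\int_{1/\lambda_n}^{t_2}|\tilde\omega_s-\lambda_n|\,ds=O(1)$. Hence, on $[1/\lambda_n,t_2]$,
\begin{equation}\label{decay}
|\hat z_t|\le Cn^{-1/k}e^{-\lambda_nt},\qquad\text{and}\qquad\hat z_t\ge cn^{-1/k}e^{-\lambda_nt}\ \text{ if }z_{t_1}\ge c/\ell .
\end{equation}

\begin{proof}[Proof of Proposition \ref{upper}]
Call a graph \emph{central} if it lies in $\GG(y,O(\theta_n))$ for some $y=p+O(n^{-1/k})$. From a central graph we can take $t_0=0$. On $[0,\ell]$ we have $y^\pm=p+O(n^{-1/k})$, because $\ell\theta_n\ll n^{-1/k}$. So $\KK(X_s)\ge-Cn^{-1/k}$ there, by \eqref{crude}. On $[\ell,t_2]$, equation \eqref{zhat} gives $|z_s|\le Cn^{-1/k}e^{-c\lambda_ns}+C\Delta_n\log n$. By Lemma \ref{curv} and \eqref{slope},
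\[
\KK(X_s)\ge\lambda_n-C\lambda_n\big(e^{-c\lambda_ns}+n^{-1/k}+n^{1/k}\Delta_n\log n\big)-C\theta_n^2 .
\]
The errors have a bounded integral over $[0,t_2]$. So Lemma \ref{gradient} applies with $K(s)=\lambda_ns+O(1)$. For $|f|\le1$ and $t\in[T_*/2,2T_*]$, the function $\Phi=P_tf$ therefore satisfies
\begin{equation}\label{central}
|\nabla\Phi|\le C\lambda_n^{1/2}e^{-\lambda_nt}\qquad\text{at central graphs.}
\end{equation}

Let $Q_s$ be the semigroup in which every edge is updated with the constant probability $p$. It satisfies $\partial_eQ_s=e^{-s}Q_s\partial_e$. Start $X$ in an admissible box, and put $s_0=1/\lambda_n$ and $s_1=s_0+\ell$. Differentiating $s\mapsto\E\,Q_{s_1-s}\Phi(X_s)$, we get
\[
\E\,\Phi(X_{s_1})-\E\,Q_\ell\Phi(X_{s_0})=\int_{s_0}^{s_1}e^{-(s_1-s)}\,\E\sum_e\big(q_e(X_s)-p\big)\,Q_{s_1-s}\partial_e\Phi(X_s)\,ds .
\]
By \eqref{zhat} and \eqref{decay}, w.o.p.\ $X_s$ is central on $[s_0,s_1]$. The vector $(q_e-p)_e$ then has Euclidean norm $O(n^{1-1/k})$. By \eqref{ito} with $r=0$ and \eqref{relax}, the dynamics $Q$ keeps a central graph central w.o.p., with larger constants. By the Cauchy--Schwarz inequality and \eqref{central}, the right-hand side is thus at most
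\[
Cn^{1-1/k}\lambda_n^{1/2}e^{-\lambda_nt}+o(1)\le C'e^{-\lambda_n(t-T_*)}+o(1)
\]
in absolute value. Finally, $Q_\ell\Phi$ is within $2Ne^{-\ell}$ of the mean of $\Phi$ under $G(n,p)$, which does not depend on the starting point. Taking $t=T_*+A/\lambda_n-s_1$ completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{lower}]
Define $t_3$ by $n^{-1/k}e^{-\lambda_nt_3}=\Delta_n\log^2n$. On $[t_3,t_2]$ we have $z_t=O(\Delta_n\log^2n)$. By \eqref{slope}, equation \eqref{zeq} becomes $dz_t=-\lambda_nz_t\,dt+o(\lambda_n\Delta_n)\,dt+dM_t$ there. The integral $\int_{t_3}^te^{-\lambda_n(t-s)}dM_s$ has variance at most $1/(2N\lambda_n)$. Hence, for each $t\in[t_3,t_2]$,
\[
z_t=e^{-\lambda_n(t-t_3)}z_{t_3}+O_\P(\Delta_n),
\]
uniformly in $t$ and in the starting point. The admissible boxes carry $\mu_n$-mass $1-o(1)$. So the choice $t=t_2$ shows that $m=p_n+O_\P(\Delta_n)$ under $\mu_n$.

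Now start in $\GG(p+\delta/4,\theta_n)$. As in \eqref{entry}, w.o.p.\ $z_{t_1}\ge c/\ell$. Then $z_{t_3}\ge c\Delta_n\log^2n$ by \eqref{zhat} and \eqref{decay}. Since $n^{-1/k}e^{-\lambda_nT_*}\asymp\Delta_n$, at time $T_*-A/\lambda_n$ we have $z\ge ce^A\Delta_n-O_\P(\Delta_n)$. The event $\{m-p_n\ge ce^A\Delta_n/2\}$ separates the two laws.
\end{proof}

\subsubsection{Final step: The total mixing time}
Theorem \ref{main1} follows from Propositions \ref{upper} and \ref{lower}, since the whole cube is admissible.

\begin{proof}[Proof of Theorem \ref{main2}]
Let $t\le n$. By \eqref{box} and Proposition \ref{upper},
\[
\dd(t+T_*+A/\lambda_n)\le\P(S^+\vee S^->t)+Ce^{-A}+o(1).
\]
Before $S^\pm$ the density of $X^\pm$ is bounded away from $p_*$, whereas $m\to p_*$ under $\mu_n$. So
\[
\dd(t)\ge\max\{\P(S^+>t),\P(S^->t)\}-o(1).
\]
By \eqref{Spm}, at most three time scales compete. They are $T_*\asymp n^{1-1/k_*}\log n$, then $T^+\vee T^-\asymp n^{1-1/k'}$ for an even $k'$ if there is an open tangency, and $n^{2/3}$ if there is a marginal one. No two of them have the same order, so one dominates. If it is the second, the two bounds give (i). If it is the first, they give (i) together with Proposition \ref{lower}, whose hypothesis then holds. If it is the third, they give the limit in (ii). There is then no cutoff, because $\TT$ is positive, finite and not constant.
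\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
(ii) There are $y_1<y_2$ with $g(y_1)<0<g(y_2)$. Apply Proposition \ref{sandwich} with a small constant $\eta$, once to the empty and once to the complete graph. With probability tending to one, $m(X^-_t)\le y_1+O(\eta)$ and $m(X_t^+)\ge y_2-O(\eta)$ for all $t\le e^{cn}$. Hence $\bar\dd(e^{cn})\to1$.

(i) Put $\Lambda=n^{1-1/k}$, with $k$ as in the statement. The argument just given shows that $m(X^+_t)\ge p_*-\delta$ up to time $e^{cn}$. Together with Proposition \ref{trap}, this gives $\bar\dd(e^{c\Lambda})\to1$, and hence the lower bound.

For the upper bound, note that every tangency below $p_*$ has order at most $k$, because those of order at least four are closed. Replace $\beta_1$ by $\beta_1+A/(2n)$. This adds $A/n$ to every $h_e$. Its only effect on Propositions \ref{sandwich}, \ref{reduction} and \ref{passage} is to replace $\Psi_1$ by $\Psi_1-A$, and so $\gamma$ by $\gamma+A\chi$. For a large constant $A$, all tangencies below $p_*$ become open. Under the law $\P'$ of the modified chain from the empty graph, the event
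\[
\mathcal E=\big\{S^-\le C\Lambda,\ X^-_{S^-}\in\GG(y_-,C\theta_n)\big\}
\]
then has probability at least $1/2$.

The flip rates of the two chains are bounded below and differ by $O(1/n)$. So the relative entropy $\mathrm{Ent}(\P'|\P)$ on $[0,C\Lambda]$ is $O(Nn^{-2}\Lambda)=O(\Lambda)$. The entropy inequality $\P'(\mathcal E)\log(1/\P(\mathcal E))\le\mathrm{Ent}(\P'|\P)+\log2$ gives $\P(\mathcal E)\ge e^{-C\Lambda}$.

We return to the original dynamics. On $\mathcal E$, start a new chain from the complete graph at time $S^-$. It dominates all chains from then on, and all tangencies above $p_*$ are open. As in \eqref{box}, with conditional probability $1-o(1)$ all chains lie in one admissible box at time $n$. Since $T_*=o(n)$, Proposition \ref{upper} gives $\bar\dd(2n)\le1-e^{-C\Lambda}/2$. By submultiplicativity, $\tm\le Cne^{C\Lambda}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{tri}]
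Here $\Psi=h+\alpha y^2$, $a=\alpha y$, $b=\alpha$ and $\Psi_1=2\alpha y^2$. The function $\Psi(y)-\log\frac y{1-y}$ has a negative third derivative, so there are at most three fixed points, counted with multiplicity. The point $p$ is a degenerate fixed point exactly when \eqref{curve} holds, and then
\[
\gamma(p)=\frac{1+5p-18p^2}{8p},\qquad\frac{\varphi''(p)}2=\frac{2-3p}{2p(1-p)} .
\]
For $p=2/3$ it is the only fixed point, with $k=3$, $\kappa_p=-9/4$ and $\gamma(p)=-11/16$. The last value agrees with \cite{LSSX}. Thus $\lambda_n=3(33/32)^{2/3}n^{-2/3}$, and Theorem \ref{main1} gives (i). For $p\ne2/3$ it is a tangency of order two, and the one other fixed point is simple. The tangency is open for $p<p_0$ and for $p>2/3$, marginal for $p=p_0$, and closed for $p_0<p<2/3$. Theorems \ref{main2} and \ref{main3} give (ii)--(iv).
\end{proof}

\end{document}
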